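\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\T}{\mathbf T}
\newcommand{\R}{\mathbf R}
\newcommand{\bD}{\mathbf D}
\newcommand{\bq}{\mathbf q}
\newcommand{\bth}{\boldsymbol\theta}
\newcommand{\F}{\mathfrak F}
\newcommand{\p}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fc}{\mathfrak c}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\rk}{rk}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{core}[theo]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{rmk}[subsubsection]{Remark}

\title{Converse theorems imply main conjectures: Selmer bounds without Euler systems}
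\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A main conjecture of Iwasawa theory consists of two divisibilities. One is usually proved by congruences between automorphic forms, and the other by an Euler system or a class number formula. We show that the first kind of input suffices, provided it is available for tamely ramified twists. Consider a family of $p$-adic Galois representations of any rank over any number field, with large image and suitable local conditions. A purely qualitative converse theorem (if the $L$-value vanishes, the Selmer group does not) then implies the sharp upper bound on the Selmer group of the family. It is enough to know the converse for twists that are highly congruent to a Zariski dense set of specializations. If the converse holds everywhere, the main conjecture follows up to a power of the uniformizer. We also give two forms that involve only characters in characteristic zero, and deduce an analogue of Kolyvagin's conjecture. The results are implications: no converse theorem is proved here.
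\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a number field and $p$ an odd prime. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\pi$ and residue field $k$, and let $\Lambda=\cO[[X_1,\dots,X_d]]$, $d\ge 0$, with maximal ideal $\m$. Let $\T$ be a free $\Lambda$-module of finite rank with a continuous action of $G_K$, unramified outside a finite set $\Sigma$ of places containing those above $p\infty$. Suppose that neither $\overline T=\T/\m$ nor its Tate dual has $G_K$-invariants. A balanced choice of local conditions (\S\ref{selmer sec}) gives a Selmer group, with characteristic power series $D\in\Lambda$. If $\theta\in\Lambda$ is the $p$-adic $L$-function of $\T$, the main conjecture predicts:
\begin{equation}
(\theta)=(D).
\end{equation}
For $d=0$ this is the $p$-part of the Bloch--Kato formula. The divisibility $D\mid\theta$ contains statements like Kolyvagin's theorem that a nonzero $L$-value forces a finite Selmer group. The divisibility $\theta\mid D$ contains their converses; it is from such a divisibility that Sweeting \cite{Sw} deduces Kolyvagin's conjecture and a $p$-converse theorem for modular forms. In this paper we argue in the other direction. We start from a converse theorem and deduce both divisibilities, including the one for which an Euler system is normally required.

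For a squarefree ideal $m$ of $K$ prime to $\Sigma$, let $\nu(m)$ be its number of prime factors and $G_m=\Gal(K(m)/K)$ the maximal $p$-quotient of the ray class group modulo $m$. A \textbf{theta system} is a collection of elements $\theta_m\in\Lambda[G_m]$ such that, for each prime $\ell\nmid m$ outside $\Sigma$, the image of $\theta_{m\ell}$ in $\Lambda[G_m]$ is
\begin{equation}\tag{Eul}\label{Eul}
(\text{unit})\cdot\det\bigl(1-N\ell^{-1}\Frob_\ell\mid \T\otimes\Lambda[G_m]\bigr)\cdot\theta_m\pmod{N\ell-1}.
\end{equation}
Stickelberger elements and Mazur--Tate elements \cite{MT} satisfy relations of this form. We fix a theta system and write $\theta\in\Lambda$ for the value of $\theta_1$ at the trivial character. No interpolation property will be used.

For a homomorphism $\varphi:\Lambda[G_m]\to A$, let $\Sel_m(\varphi)$ be the Selmer group of the corresponding twist of $\T$, with no conditions at the primes dividing $m$. It is the kernel of the specialization of a square matrix over $\Lambda[G_m]$, whose determinant we call $D_m$.

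A \textbf{point} of $\Lambda$ is a map $x:\Lambda\to F$ which is either the residue map to $F=k$ (the \textbf{closed point}), or a continuous $\cO$-algebra map to a $p$-adic field (a \textbf{$p$-adic point}). Write $\p_x$ for its kernel and $M_x=\T\otimes_xF$. Let $\Omega_0$ be the compositum of $K(\mu_{p^\infty},(K^\times)^{1/p^\infty})$ and all the $K(m)$. We call $x$ \textbf{admissible} if the local conditions specialize to ordinary Selmer conditions at $x$ (condition \eqref{loc} of \S\ref{selmer sec}), and:
\begin{align}
&M_x\text{ is an irreducible $F[G_K]$-module;}\tag{irr}\label{irr}\\
&\text{some $z\in G_{\Omega_0}$ acts on $\T$ by a scalar whose image in $F$ is not $1$;}\tag{sclr}\label{sclr}\\
&\text{some $\tau\in G_{\Omega_0}$ has $\det(1-\tau\mid\T)=0$ and $\dim_F M_x/(\tau-1)=1$.}\tag{rk}\label{rk}
\end{align}
Hypotheses of this kind are customary in Euler system arguments. No self-duality is assumed.

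For a $p$-adic point $y:\Lambda\to F$, consider the following converse statement for twists that are highly congruent to $y$:
\[
(\mathrm{conv}_y)\hspace{0.4cm}\left\lbrace\parbox{13.3cm}{For each $t$ there is $c\geq1$ as follows. For each finite extension $\cO'$ of $\cO_F$ and each $r$, there is $j$ such that: if $\nu(m)\le t$, and $\chi:G_m\to(\cO'/p^j)^\times$ is a character with $\chi\equiv1\pmod{p^c}$ and $\theta_m(y,\chi)=0$, then $p^r\Sel_m(y,\chi)\neq0$.}\right.
\]
This asks for a single Selmer class of large order, and it requires no uniformity in $y$. We also consider an upper bound at $y$ with an arbitrary error:
\[
(\mathrm{bd}_y)\hspace{0.4cm}\text{For each $t$ there is $c$ such that $p^c\theta_m(y)\in D_m(y)\,\cO_F[G_m]$ whenever $\nu(m)\le t$.}
\]

\begin{theo}\label{A}
Suppose that the $p$-adic points $y$ at which $(\mathrm{conv}_y)$ or $(\mathrm{bd}_y)$ holds are Zariski dense in $\Lambda$. Then, for every admissible point $x$,
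\[
D\mid\theta\quad\text{in }\Lambda_{\p_x}.
\]
In particular, $\theta(x)\ne0$ implies $\Sel(M_x)=0$. If the closed point is admissible, then $D\mid\theta$ in $\Lambda$.
\end{theo}

The points $y$ need not be admissible or close to $x$. They could, for example, be classical points of very regular weight. The second alternative says that Euler system bounds at such points, however poor their error terms, give the sharp bound on the whole family without any interpolation of the Euler system.

Taking $d=0$, with the Kummer local conditions of (\ref{examples}), gives:

\begin{core}\label{B}
Let $\mathcal A/K$ be an abelian variety of dimension $g$, with any reduction at $p\ge5$, such that the image of $G_K$ on $T_p\mathcal A$ contains $\mathrm{Sp}_{2g}(\Z_p)$. If a theta system for $T_p\mathcal A$ satisfies $(\mathrm{conv}_y)$ at the point $y:\Z_p\to\Q_p$, and $\theta\neq0$, then $\Sel_{p^\infty}(\mathcal A/K)$ is finite.
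\end{core}

\subsection{The main conjecture}
The hypothesis of Theorem \ref{A} survives multiplying every $\theta_m$ by a fixed nonzero element of $\Lambda$, so it cannot imply equality. For equality we need the converse at all zeros. We consider two versions, one modulo powers of $p$ and one in characteristic zero:
\[
(\mathrm{conv})\hspace{0.4cm}\left\lbrace\parbox{13.3cm}{For all $t$, $r$ and each finite extension $\cO'$ of $\cO$, there is $j$ such that: if $\nu(m)\le t$ and an $\cO$-algebra map $\varphi:\Lambda[G_m]\to\cO'/p^j$ kills $\theta_m$, then $p^r\Sel_m(\varphi)\ne0$.}\right.
\]
\[
(\mathrm{conv}^0)\hspace{0.4cm}\left\lbrace\parbox{13.3cm}{If $y$ is a $p$-adic point, $\chi:G_m\to\overline\Q_p^\times$ is ramified at every prime dividing $m$, and $\theta_m(y,\chi)=0$, then the Selmer group of the vector space $M_y\otimes\chi$ is nonzero.}\right.
\]
With the second we will assume:
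\begin{equation}\tag{var}\label{var}
\text{some $g\in G_{\Omega_0}$ acts on $\T$ by a scalar $\gamma\in1+\m$ with $\gamma\not\equiv1\pmod\pi$.}
\end{equation}
This says that the family includes a non-cyclotomic twisting variable.

\begin{theo}\label{C}
\begin{enumerate}
\item Suppose $(\mathrm{conv})$ holds. Then for each admissible $x$ there is $a\geq 0$ such that $(\theta)=(\pi^aD)$ in $\Lambda_{\p_x}$.
\item Suppose $(\mathrm{conv}^0)$ and \eqref{var} hold, the closed point is admissible, and $\pi\nmid\theta$. Then $(\theta)=(D)$ in $\Lambda$.
\end{enumerate}
\end{theo}

Thus in (2) a set-theoretic inclusion of zeros, for all twists, gives both divisibilities with their multiplicities. A cyclotomic family need not satisfy \eqref{var}. There we obtain the same conclusion from the usual form of the lower bound.

\begin{theo}\label{D}
Let $\T=T\otimes_\cO\cO[[\Gal(K_\infty/K)]]$, where $K_\infty/K$ is a $\Z_p^d$-extension containing the cyclotomic $\Z_p$-extension. Suppose the closed point is admissible and $\pi\nmid\theta$. Suppose that, for every $m$ and every character $\chi$ of $G_m$ ramified at all primes dividing $m$,
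\[
\theta_m(\chi)\mid D_m(\chi)\quad\text{in }(\Lambda\otimes_\cO\cO[\chi])[1/p].
\]
Then $(\theta)=(D)$ in $\Lambda$.
\end{theo}

The proofs also give the analogue of Kolyvagin's conjecture for the theta system.

\begin{core}\label{E}
Assume the hypotheses of Theorem \ref{C}(2) or Theorem \ref{D}, and let $s=\dim_k\Sel(\overline T)$. Then there are $m=\ell_1\cdots\ell_s$ and characters $\psi_i:G_m\to\mathbb F_p$, ramified exactly at $\ell_i$, such that, writing $\theta_m=\sum_g a_gg$,
\[
\sum_{g\in G_m}a_g\,\psi_1(g)\cdots\psi_s(g)\ne0\quad\text{in }k.
\]
\end{core}

These results have a clear limitation. We do not verify a converse hypothesis for any representation, so we claim no new unconditional case of the main conjecture or of the Birch and Swinnerton-Dyer conjecture. What is proved is that, under the stated hypotheses, the converse is the only input needed.

\subsection{Comparison to previous results}
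Proofs of main conjectures by Ribet's method obtain the opposite divisibility from a second source. This is the class number formula in Mazur--Wiles \cite{MW} and Dasgupta--Kakde \cite{DK}, and Kato's Euler system \cite{Ka} in Skinner--Urban \cite{SU}. The idea that congruences should also yield upper bounds is due to Urban, who uses them to construct Euler systems; see \cite{Ur} for adjoint representations. Our argument constructs no cohomology classes and uses no automorphic forms. We do not know of an earlier result deducing one divisibility from the other for general representations.

Non-vanishing statements like Corollary \ref{E} were conjectured by Kolyvagin for Heegner points and by Kurihara for modular symbols. They are deduced from main conjectures, with the help of an Euler system, in \cite{Sw,BCGS,Ki}.

Several of our tools are borrowed. Patching along an ultrafilter of auxiliary primes follows Sweeting \cite{Sw}. Tame character variables appear in work of Wake \cite{Wa} and Kriz--Nordentoft \cite{KN}. Choosing Frobenius elements so that no Selmer class deforms to first order in a tame variable is a main step in the converse theorem for elliptic curves over $\Q$ announced by OpenAI \cite{OA}, as explained by Burungale--Tian \cite{BT}; there the Euler factors at the auxiliary primes are nonzero, whereas we make them vanish. Our primes are chosen as in Mazur--Rubin \cite{MR}, and Proposition \ref{leading} is a patched form of the non-vanishing of the basic Kolyvagin system of rank zero, for which see Kurihara--Sakamoto \cite{KS}. The new ingredient is the factorization argument of \S\S\ref{factor sec}--\ref{proof sec}.

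\subsection{Overview of the proofs}
Let $s=\dim\Sel(M_x)$. We choose $s$ sequences of Kolyvagin primes that detect this Selmer group and its dual, together with one further sequence of primes. Patching gives power series $\bth,\bD\in\Lambda[[Y_0,\dots,Y_s]]$. Modulo $(\p_x,Y_0)$, the series $\bD$ is a unit times $Y_1\cdots Y_s$. So near $x$ the hypersurface $\bD=0$ is reduced, and each of its components is determined by any one of the variables $Y_i$ that it accounts for.

The Euler factor at the $i$th Kolyvagin prime vanishes when $Y_0=0$. Hence $\bth$ has a trivial zero along $Y_0=Y_i=0$, and some component of $\bth=0$ contains this locus. The locus lies over every point of $\Lambda$, so the component can be identified at the points $y$, where the converse hypothesis shows that it is a component of $\bD=0$. At $x$ it must be the component that accounts for $Y_i$. Thus every component of $\bD=0$ through $x$ is a component of $\bth=0$, and $\bD\mid\bth$. Cancelling Euler factors gives $D\mid\theta$.

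\subsection*{Structure of the paper}
Section \ref{selmer sec} defines the determinants $D_m$. In \S\ref{patch sec} we choose auxiliary primes and patch, and in \S\ref{leading sec} we compute the leading term of $\bD$. In \S\ref{factor sec} we turn each converse hypothesis into a statement about prime factors. The main results are proved in \S\ref{proof sec}.

\section{Selmer complexes}\label{selmer sec}

\subsection{Local conditions}
\subsubsection{}
For a Galois module $M$ that is free over a ring $A$, write $M^*=\mathrm{Hom}_A(M,A)(1)$. Let $\Sigma_f$ be the set of finite places in $\Sigma$, and $G_{\Sigma m}$ the Galois group of the maximal extension of $K$ unramified outside $\Sigma$ and $m$. We use that the continuous cohomology of $G_{\Sigma m}$ and of local Galois groups, with coefficients in a finite free module over a complete Noetherian local ring with finite residue field of characteristic $p$, is a perfect complex that commutes with derived base change \cite[Proposition 1.6.5]{FK}. Tensor products of complexes are derived.

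\subsubsection{}
For $v\in\Sigma_f$, let $\Lambda_v$ be the completed group algebra over $\Lambda$ of the unramified $\Z_p$-extension of $K_v$, and give $\T_v=\T\otimes_\Lambda\Lambda_v$ the diagonal action. A \textbf{local condition} is a complex $U_v$ of finite free $\Lambda_v$-modules in degrees $0,1,2$, with a morphism
\[
U_v\to R\Gamma(K_v,\T_v)
\]
such that $H^0(U_v\otimes k)\to H^0(K_v,\overline T)$ is injective. We fix local conditions that are \textbf{balanced}, meaning that
\begin{equation}\label{balanced}
\sum_{v\in\Sigma_f}\chi(U_v)+\sum_{v\mid\infty}\dim_kH^0(K_v,\overline T)=0,
\end{equation}
where $\chi(U_v)$ is the alternating sum of ranks. The local requirement in the definition of an admissible point $x:\Lambda\to F$ is:
\begin{equation}\tag{loc}\label{loc}
H^2(U_v\otimes F)=0,\text{ and }H^i(U_v\otimes F)\to H^i(K_v,M_x)\text{ is bijective for $i=0$ and injective for $i=1$,}
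\end{equation}
for all $v\in\Sigma_f$. Here $\Lambda_v\to F$ is the augmentation followed by $x$.

\subsection{Selmer determinants}
\subsubsection{}
Let $R_m=\Lambda[G_m]$, a local ring with residue field $k$, and let $G_K$ act diagonally on $\T_m=\T\otimes R_m$. Since $K(m)/K$ is unramified at $v\in\Sigma_f$, there is a natural map $\Lambda_v\to R_m$. Following Nekov\'a\v r \cite{Ne}, define $C_m$ by the triangle
\begin{equation}\label{cone}
C_m\to R\Gamma(G_{\Sigma m},\T_m)\oplus\bigoplus_{v\in\Sigma_f}U_v\otimes R_m\to\bigoplus_{v\in\Sigma_f}R\Gamma(K_v,\T_m).
\end{equation}
For $\varphi:R_m\to A$, put $C_m(A)=C_m\otimes A$ and $\Sel_m(\varphi)=H^1(C_m(A))$. If only a map $\Lambda\to A$ is specified, we extend it by the trivial character of $G_m$.

\begin{prop}\label{determinant}
\begin{enumerate}
\item $C_m$ is represented by a square matrix $R_m^a\to R_m^a$ in degrees $1,2$, with $a$ bounded in terms of $\nu(m)$.
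\item The determinants $D_m$ of these matrices form a theta system.
\end{enumerate}
\end{prop}
\begin{proof}
We have $H^0(C_m(k))=0$, because $H^0(K,\overline T)=0$ and each $H^0(U_v\otimes k)$ injects into $H^0(K_v,\overline T)$. By Poitou--Tate duality, $H^3(C_m(k))$ is a quotient of the dual of $H^0(K,\overline T^*)=0$. The global and local Euler characteristic formulas show that the Euler characteristic of $C_m(k)$ is the left side of \eqref{balanced}. A minimal representative of $C_m$ is therefore a square matrix in degrees $1,2$, of size $\dim_kH^1(C_m(k))$. Its determinant generates the Fitting ideal of $H^2(C_m)$.

For $\ell\nmid m$, the localization sequence gives a triangle
\begin{equation}\label{add prime}
C_m\to C_{m\ell}(R_m)\to\bigl[\T_m(-1)\xrightarrow{\Frob_\ell-1}\T_m(-1)\bigr],
\end{equation}
with the last complex in degrees $1,2$. So the middle term is represented by a block triangular matrix. This gives \eqref{Eul} for the $D_m$, and shows that each prime of $m$ increases $a$ by at most $\rk\T$.
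\end{proof}

We let $D\in\Lambda$ be the value of $D_1$ at the trivial character. It generates the characteristic ideal of $H^2(C_1(\Lambda))$, and is zero if that module is not torsion.

\subsubsection{}\label{equal dims}
Suppose $x$ satisfies \eqref{loc}, and let $M=M_x$. By \eqref{cone}, $H^1(C_1(F))$ is the Selmer group $\Sel(M)\subset H^1(G_\Sigma,M)$ defined by the subspaces $L_v=H^1(U_v\otimes F)$. Let $\Sel(M^*)$ be defined by their orthogonal complements. The Greenberg--Wiles formula and \eqref{balanced} give
\[
\dim\Sel(M)-\dim\Sel(M^*)=\sum_{v\in\Sigma_f}\bigl(\dim L_v-\dim H^0(K_v,M)\bigr)-\sum_{v\mid\infty}\dim H^0(K_v,M)=0.
\]

\subsection{Examples}
\subsubsection{}\label{examples}
Let $\mathcal A$ be as in Corollary \ref{B}, with $\Lambda=\Z_p$ and $\T=T_p\mathcal A$. For $v\nmid p$ take $U_v=0$. For $v\mid p$, fix a small $\cO_{K_v}$-lattice in $\mathrm{Lie}(\mathcal A/K_v)$, and extend scalars to the rings of integers in the unramified $\Z_p$-tower. The inverse limit under traces is a free $\Lambda_v$-module of rank $g[K_v:\Q_p]$. Let $U_v$ be this module in degree $1$, mapped to $H^1(K_v,\T_v)$ by the exponential and Kummer maps. These conditions are balanced. They satisfy \eqref{loc} at $\Z_p\to\Q_p$, where $\Sel(M)=H^1_f(K,V_p\mathcal A)$.

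The extension $\Omega_0/K$ is solvable and $\mathrm{Sp}_{2g}(\Z_p)$ is topologically perfect for $p\ge5$, so the image of $G_{\Omega_0}$ contains $\mathrm{Sp}_{2g}(\Z_p)$. We may take $z=-1$ and $\tau=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)\oplus(-1_{2g-2})$. Thus the point $\Z_p\to\Q_p$ is admissible.

\subsubsection{}
Suppose in addition that $g=1$ and that the reduction above $p$ is good ordinary. Let $\T$ be the deformation of $T_p\mathcal A$ over a $\Z_p^d$-extension, with Greenberg's conditions above $p$ and the unramified conditions elsewhere. Then the closed point is admissible if the primes above $p$ are not anomalous and $p$ divides no Tamagawa number.

\section{Auxiliary primes and patching}\label{patch sec}

\subsection{Auxiliary primes}
\subsubsection{}
Fix finite Galois extensions $L_1\subset L_2\subset\cdots$ of $K$ whose union is the maximal extension unramified outside $\Sigma$.

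\begin{lemma}\label{primes}
Let $\sigma_0,\dots,\sigma_s\in G_{\Omega_0}$ and $n\ge1$. There are distinct primes $\ell_0,\dots,\ell_s\notin\Sigma$ and surjections $\psi_i:G_K\to\Z/p^n$ such that:
\begin{enumerate}
\item $N\ell_i\equiv1\pmod{p^n}$, and $\sigma_i$ restricts to a Frobenius element of $\ell_i$ in $\Gal(L_n/K)$;
\item $\psi_i$ is totally ramified at $\ell_i$ and unramified elsewhere;
\item for $i\ge1$, we have $\psi_0(\Frob_{\ell_i})=1$, and $\psi_{i'}(\Frob_{\ell_i})=0$ for all $i'\notin\{0,i\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a finite set $\mathcal S$ of primes, let $V_{\mathcal S}\subset K^\times/K^{\times p^n}$ be the finite group of classes whose valuations outside $\mathcal S$ are divisible by $p^n$. It is the dual Selmer group for the characters $G_K\to\Z/p^n$ that are locally trivial at $\mathcal S$ and unramified elsewhere. Suppose $\ell\notin\mathcal S\cup\Sigma$ splits completely in $K_{\mathcal S}=K(\mu_{p^n},V_{\mathcal S}^{1/p^n})$. Then $V_{\mathcal S}$ is locally trivial at $\ell$. By Poitou--Tate duality, there is a character onto $\Z/p^n$ which is totally ramified at $\ell$, locally trivial at $\mathcal S$, and unramified elsewhere.

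Choose $\ell_0$ with Frobenius $\sigma_0$ in $L_nK_\emptyset$. Since $K_\emptyset\subset\Omega_0$, the prime $\ell_0$ splits in $K_\emptyset$, and $\psi_0$ exists. For $i\geq1$, let $\mathcal S=\{\ell_1,\dots,\ell_{i-1}\}$, and let $L'$ be the compositum of $L_n$, $K_{\mathcal S}$, and the fields cut out by $\psi_1,\dots,\psi_{i-1}$. It is unramified at $\ell_0$, hence linearly disjoint from the field cut out by $\psi_0$. By Chebotarev's theorem, there is a new prime $\ell_i$ with Frobenius $\sigma_i$ in $L'$ and with $\psi_0(\Frob_{\ell_i})=1$. As $\sigma_i$ fixes $\Omega_0$, this prime splits in $K_{\mathcal S}$ and in the fields cut out by $\psi_1,\dots,\psi_{i-1}$. The first paragraph now supplies $\psi_i$.
\end{proof}

\subsection{Patched theta elements}
\subsubsection{}\label{patching}
Fix a non-principal ultrafilter $\F$ on the positive integers. Every sequence in a compact Hausdorff space has a limit along $\F$. Given $\sigma_0,\dots,\sigma_s$, apply Lemma \ref{primes} for each $n$ to obtain $\ell_{i,n}$ and $\psi_{i,n}$, and put $m_n=\prod_i\ell_{i,n}$. Let
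\[
\R=\Lambda[[Y_0,\dots,Y_s]],
\]
a compact regular local ring, and in particular a unique factorization domain. Define $\Lambda$-algebra maps
\[
\varphi_n:R_{m_n}\to\R/\bigl((1+Y_i)^{p^n}-1\bigr)_{0\le i\le s},\qquad g\mapsto\prod_i(1+Y_i)^{\psi_{i,n}(g)}.
\]
The ideals on the right tend to zero. So arbitrary lifts of $\varphi_n(\theta_{m_n})$ have a well-defined limit $\bth\in\R$ along $\F$.

By Proposition \ref{determinant}, the matrices representing $C_{m_n}$ have the same size for $\F$-many $n$. Let $\mathbf N$ be their limit, and $\bD=\det\mathbf N$. For any continuous map from $\R$ to a finite ring $A$, and for $\F$-many $n$, the image of $\bth$ in $A$ is that of $\theta_{m_n}$, and the image of $\mathbf N$ represents $C_{m_n}(A)$.

\begin{lemma}\label{relations}
Put $e_0=\det(1-\sigma_0\mid\T)$, and $e_i=\det(1-(1+Y_0)\sigma_i\mid\T)$ for $i\ge1$. Then:
\begin{enumerate}
\item $\bth\in(Y_i,e_i)$ for each $i\geq1$.
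\item $\bth|_{Y_1=\dots=Y_s=0}=e_1\cdots e_s\,\theta'$, where $\theta'\in\Lambda[[Y_0]]$ and $\theta'|_{Y_0=0}$ is a unit times $e_0\theta$.
\end{enumerate}
The same holds with $\bD,D$ in place of $\bth,\theta$.
\end{lemma}
\begin{proof}
Modulo $Y_i$, the map $\varphi_n$ factors through $R_{m_n/\ell_{i,n}}$. For $i\geq 1$, Lemma \ref{primes}(3) shows that it sends the Euler factor at $\ell=\ell_{i,n}$ to $\det(1-N\ell^{-1}(1+Y_0)\Frob_\ell\mid\T)$. By Lemma \ref{primes}(1), this tends to $e_i$, and $N\ell-1$ tends to $0$. Now (1) follows by taking the limit of \eqref{Eul}. For (2), apply \eqref{Eul} to remove $\ell_{1,n},\dots,\ell_{s,n}$, and then $\ell_{0,n}$; a limit of units is a unit. The statement for $\bD$ follows in the same way from Proposition \ref{determinant}(2).
\end{proof}

For $i\ge1$, the element $e_i$ is a polynomial in $Y_0$ with unit leading coefficient. So it is nonzero, and remains so after specializing $\Lambda$. This is the purpose of the variable $Y_0$.

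\section{The leading term of the patched determinant}\label{leading sec}

\subsection{Choice of Frobenius elements}
\subsubsection{}\label{choice setup}
Fix an admissible point $x:\Lambda\to F$, and put $M=M_x$ and $s=\dim_F\Sel(M)$. Fix also $\sigma\in G_{\Omega_0}$ with $\dim_FM/(\sigma-1)=1$. Since $\sigma$ fixes $\mu_{p^\infty}$, the space $M^*/(\sigma-1)$ is also a line. Let $\Omega$ be the extension of $\Omega_0$ cut out by $\T$. If $\sigma'\in\sigma G_\Omega$, evaluating a cocycle at $\sigma'$ gives a well-defined map $H^1(K,M)\to M/(\sigma-1)$, and similarly for $M^*$.

\begin{lemma}\label{detect}
There are $\sigma_1,\dots,\sigma_s\in\sigma G_\Omega$ such that evaluation gives isomorphisms
\[
\Sel(M)\xrightarrow{\sim}\bigl(M/(\sigma-1)\bigr)^s,\qquad\Sel(M^*)\xrightarrow{\sim}\bigl(M^*/(\sigma-1)\bigr)^s.
\]
\end{lemma}
\begin{proof}
The element $z$ of \eqref{sclr} is central in $\Gal(\Omega/K)$, and acts on $M$ and $M^*$ by scalars different from $1$. Hence $H^1(\Omega/K,M)=H^1(\Omega/K,M^*)=0$. A nonzero class $u\in\Sel(M)$ therefore restricts to a nonzero equivariant homomorphism on $G_\Omega$, whose image spans $M$ by \eqref{irr}. Since $u(\sigma h)=u(\sigma)+\sigma u(h)$, the set of $h\in G_\Omega$ with $u(\sigma h)\in(\sigma-1)M$ is empty or a coset of a subgroup of index at least $p\ge3$. The same holds for a nonzero class in $\Sel(M^*)$, and two such cosets cannot cover $G_\Omega$. So a single element of $\sigma G_\Omega$ detects both classes. The two Selmer groups have dimension $s$ by (\ref{equal dims}), and we conclude by repeating the argument on the kernels.
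\end{proof}

\subsection{The leading term}
\subsubsection{}\label{attached}
Take $\sigma_0=z$ and $\sigma_1,\dots,\sigma_s$ as in Lemma \ref{detect}. We call the resulting $\bth,\bD\in\R$ the patched elements \textbf{attached to} $(x,\sigma)$. Now $e_0\notin\p_x$, and $e_1=\dots=e_s$; call their common value $e$. Let
\[
\rho:\R\to F[[Y_1,\dots,Y_s]]
\]
be the map given by $x$ on $\Lambda$ and by $Y_0\mapsto0$. Since $\rho(e)=\det(1-\sigma\mid M)=0$, Lemma \ref{relations}(1) shows that
\begin{equation}\label{divisible}
Y_1\cdots Y_s\quad\text{divides both }\rho(\bth)\text{ and }\rho(\bD).
\end{equation}

\begin{prop}\label{leading}
The series $\rho(\bD)$ is a unit times $Y_1\cdots Y_s$.
\end{prop}
\begin{proof}
By \eqref{divisible}, it suffices to show that $\rho(\bD)$ vanishes to order at most $s$ on the diagonal $Y_1=\dots=Y_s=Y$.

If $x$ is a $p$-adic point, let $\cO'=\cO_F$; if $x$ is the closed point, let $\cO'=k$. Put $T=\T\otimes_x\cO'$. Let $S=H^1(C_1(\cO'))$, which is free of rank $s$, and let $S^*\subset H^1(G_\Sigma,T^*)$ be a free submodule of rank $s$ spanning $\Sel(M^*)$. For $j\geq1$, put $A=\cO'/p^j$ and $T_A=T/p^j$. We consider $n\geq j$ so large that $T_A$, $T_A^*$, and the reductions of cocycles representing bases of $S$ and $S^*$, all factor through $\Gal(L_n/K)$. We drop $n$ from the notation. A family of modules or maps, indexed by such pairs $(j,n)$, is \textbf{negligible} if it is killed by a single nonzero element of $\cO'$.

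For $i\ge1$ we have $H^1_{\mathrm{ur}}(K_{\ell_i},T_A)=T_A/(\sigma-1)$, and localization of classes in $S$ is evaluation at $\sigma_i$. The same holds for $T^*_A$. So by Lemma \ref{detect} the maps
\begin{equation}\label{localizations}
S/p^j\to\bigoplus_{i\ge1}H^1_{\mathrm{ur}}(K_{\ell_i},T_A),\qquad S^*/p^j\to\bigoplus_{i\ge1}H^1_{\mathrm{ur}}(K_{\ell_i},T^*_A)
\end{equation}
have negligible kernels and cokernels.

\begin{step}
The map $S/p^j\to H^1(C_m(A))$ has negligible cokernel.
\end{step}
The cokernel of $S/p^j\to H^1(C_1(A))$ is negligible, being zero if $\cO'=k$ and $H^2(C_1(\cO'))[p^j]$ otherwise. By \eqref{add prime}, it remains to show that the residue maps
\[
\partial_i:H^1(C_m(A))\to H^1(K_{\ell_i},T_A)/H^1_{\mathrm{ur}}(K_{\ell_i},T_A)
\]
are negligible. For $i=0$, the target is killed by the scalar $z-1$. Now let $u\in H^1(C_m(A))$ and $u^*\in S^*$. Global reciprocity gives
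\[
\sum_{v\in\Sigma_f}\langle u_v,u_v^*\rangle+\sum_{i=0}^s\langle\partial_iu,u^*_{\ell_i}\rangle=0.
\]
For $v\in\Sigma_f$, the class $u_v$ comes from $H^1(U_v\otimes A)$. Since $H^2(U_v\otimes F)=0$, a fixed nonzero multiple of $u_v$ comes from $H^1(U_v\otimes\cO')$, which pairs to zero with $u^*_v$. So the sum over $i\ge1$ is negligible. Local duality and the second map in \eqref{localizations} now show that each $\partial_i$ is negligible.

\begin{step}
Let $B=A[Y]/Y^2$, and map $G_m$ to $B^\times$ by $1+Y\psi$, where $\psi=\psi_1+\dots+\psi_s$. Then the reduction map $H^1(C_m(B))\to H^1(C_m(A))$ is negligible.
\end{step}
Let $\ell=\ell_i$ with $i\ge1$. We claim that cup product with $\psi$ is an isomorphism
\begin{equation}\label{cup}
H^1_{\mathrm{ur}}(K_\ell,T_A)\xrightarrow{\sim}H^2(K_\ell,T_A).
\end{equation}
Since $N\ell\equiv1\pmod{p^j}$, neither side changes when $T_A$ is replaced by its quotient $T_A/(\sigma-1)$, on which $G_{K_\ell}$ acts trivially. The claim thus reduces to coefficients $\Z/p^j$. There it follows from local duality, because $H^1_{\mathrm{ur}}$ is its own annihilator and $\psi$ generates $H^1/H^1_{\mathrm{ur}}$.

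Suppose $u\in H^1(C_m(A))$ lifts to $H^1(C_m(B))$. Then $\psi\cup u_{\ell_i}=0$ for each $i\ge1$, since this class is the local obstruction to lifting. By Step 1, a fixed nonzero multiple of $u$ is the image of some $u'\in S/p^j$. By \eqref{cup}, $u'$ lies in the kernel of the first map in \eqref{localizations}, which is negligible.

\begin{step}
Conclusion of the proof.
\end{step}
Let $N(Y)$ be the restriction of $\rho(\mathbf N)$ to the diagonal; it has entries in $\cO'[[Y]]$. For each $j$, its image over $B$ represents $C_m(B)$ for $\F$-many $n$. Suppose that $N(Y)(u_0+Yu_1)\equiv0\pmod{Y^2}$, for vectors $u_0,u_1$ over $\cO'$. By Step 2, a fixed nonzero multiple of $u_0$ vanishes modulo every $p^j$, so $u_0=0$. Hence every elementary divisor of $N(Y)$ over $F[[Y]]$ is $1$ or $Y$, and the order of $\det N(Y)$ is the rank of $\ker N(0)$. Finally, $(\ker N(0))/p^j$ injects into $H^1(C_m(A))$. By Step 1, a fixed nonzero multiple of it is generated by $s$ elements, for every $j$. So this rank is at most $s$.
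\end{proof}

\section{From converse theorems to common factors}\label{factor sec}

In this section $\bth$ and $\bD$ are attached to a pair $(x,\sigma)$, and we assume $\theta\ne0$. Then $\bth\ne0$ by Lemma \ref{relations}(2).

\subsection{Higher congruences}

\begin{lemma}\label{zeros}
Let $y:\Lambda\to F$ be a $p$-adic point, and let $b=(b_0,\dots,b_s)$ have entries in the maximal ideal of a finite extension $\cO'$ of $\cO_F$. Assume either $(\mathrm{conv})$, or that $(\mathrm{conv}_y)$ holds and $b\equiv0\pmod{p^c}$, where $c$ is the constant for $t=s+1$. If $\bth(y,b)=0$, then $\bD(y,b)=0$.
\end{lemma}
\begin{proof}
Given $r$, let $j$ be as in the hypothesis. For $\F$-many $n$, the character $\chi_n=\prod_i(1+b_i)^{\psi_{i,n}}$ is defined modulo $p^j$, we have $\theta_{m_n}(y,\chi_n)=0$, and $\Sel_{m_n}(y,\chi_n)$ is the kernel of $\mathbf N(y,b)$ modulo $p^j$. This kernel is killed by $\bD(y,b)$ but not by $p^r$. So $\bD(y,b)$ divides no power of $p$, and is therefore zero.
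\end{proof}

\begin{prop}\label{all factors}
If $(\mathrm{conv})$ holds, then every prime factor of $\bth$ other than $\pi$ divides $\bD$.
\end{prop}
\begin{proof}
The ring $\R[1/p]$ is Jacobson, and its maximal ideals are the kernels of the maps $(y,b)$. So this follows from Lemma \ref{zeros}.
\end{proof}

\begin{prop}\label{trivial factors}
Under the hypothesis of Theorem \ref{A}, and if $s\ge1$, every prime factor $P$ of $\bth$ that lies in $\mathfrak q=(Y_0,\dots,Y_s)$ divides $\bD$.
\end{prop}
\begin{proof}
Suppose $P\nmid\bD$. The local ring $\R_{\mathfrak q}$ is regular of dimension $s+1$, so $\R_{\mathfrak q}/(P,\bD)$ is zero or has dimension $s-1$. Hence there are $w_1,\dots,w_{s-1}\in\mathfrak q$, an element $h\in\R\setminus\mathfrak q$, and an integer $N$ such that
\begin{equation}\label{parameters}
h\,\mathfrak q^N\subset(P,\bD,w_1,\dots,w_{s-1}).
\end{equation}
By density, we may choose a point $y:\Lambda\to F'$ satisfying $(\mathrm{conv}_y)$ or $(\mathrm{bd}_y)$, at which $h|_{Y=0}$, $e_0$, and $\theta$ are all nonzero. Denote images in $F'[[Y_0,\dots,Y_s]]$ by a subscript $y$. We claim that $\bth_y$ divides a power of $\bD_y$.

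If $(\mathrm{conv}_y)$ holds, the claim follows from Lemma \ref{zeros} and the Nullstellensatz for the Tate algebra of the closed polydisc of radius $|p|^c$. If $(\mathrm{bd}_y)$ holds, taking limits gives $p^c\bth_y=q\bD_y$ for some power series $q$. By Lemma \ref{relations}(2), after cancelling $e^s$ and $e_0$, we find that $p^c\theta(y)$ is a unit times $q(0)D(y)$. So $q(0)\ne0$, and $q$ is invertible. This proves the claim.

Now $h_y$ is a unit and $P_y$ divides a power of $\bD_y$. By \eqref{parameters}, the radical of $(P_y,w_{1,y},\dots,w_{s-1,y})$ is the maximal ideal. That ideal has height $s+1$, which contradicts Krull's height theorem.
\end{proof}

\begin{rmk}
Suppose that for each $t$ there is $c$ such that $p^cD_m^c\in\theta_mR_m$ whenever $\nu(m)\le t$. Then $(\mathrm{conv})$ holds, by Proposition \ref{determinant}(1) and Smith normal form, and hence so does each $(\mathrm{conv}_y)$. In particular these hypotheses are consequences of the equivariant main conjecture $(\theta_m)=(D_m)$.
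\end{rmk}

\subsection{Zeros in characteristic zero}

\begin{prop}\label{char zero factors}
Suppose $(\mathrm{conv}^0)$ holds, $d\geq1$, and $\pi$ divides neither $\theta$ nor $\det(1-\sigma\mid\T)$. Then every prime factor of $\bth$ divides $\bD$.
\end{prop}
\begin{proof}
By Lemma \ref{relations}(2), $\bth|_{Y=0}$ is not divisible by $\pi$. After a change of variables in $\Lambda$, Weierstrass preparation writes $\bth$ as a unit times a distinguished polynomial in $X_1$ over
\[
\R'=\cO[[X_2,\dots,X_d,Y_0,\dots,Y_s]].
\]
A prime factor $P$ of $\bth$ may then also be taken to be a distinguished polynomial, so that $\R/P$ is a domain which is finite and free over $\R'$.

Suppose $P\nmid\bD$. Then the norm of $\bD$ from $\R/P$ to $\R'$ is nonzero. A nonzero one-variable power series over a $p$-adic integer ring has finitely many zeros in the open unit disc. Specializing one variable at a time, we find a $p$-adic point $w$ of $\R'$ at which this norm is nonzero and each $1+Y_i$ is a nontrivial $p$-power root of unity $\zeta_i$. Let $\xi$ be a root of $P(w,X_1)$. Then $\bth(w,\xi)=0$ and $\bD(w,\xi)\neq0$.

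For large $n$, the character $\chi_n=\prod_i\zeta_i^{\psi_{i,n}}$ of $G_{m_n}$ is defined, and it is ramified at every prime dividing $m_n$. Let $f_n(X_1)$ and $g_n(X_1)$ be the specializations of $\theta_{m_n}$ and $D_{m_n}$ at $\chi_n$ and at the values of $X_2,\dots,X_d$ given by $w$. Along $\F$, they tend to $\bth(w,X_1)$ and $\bD(w,X_1)$. For $\F$-many $n$, the series $f_n$ has the same finite Weierstrass degree as $\bth(w,X_1)$, and $|f_n(\xi)|$ is the product of the distances from $\xi$ to its roots. As $f_n(\xi)\to0$, there are roots $\xi_n$ of $f_n$ tending to $\xi$. By $(\mathrm{conv}^0)$, we have $g_n(\xi_n)=0$. Taking the limit gives $\bD(w,\xi)=0$, a contradiction.
\end{proof}

\section{Proof of main results}\label{proof sec}

\subsection{Trivial zeros meet every component}
\subsubsection{}
Let $\bth,\bD$ be attached to $(x,\sigma)$, and let $\fP=(\p_x,Y_0,\dots,Y_s)\subset\R$. Let $\fc\subset\p_x$ be a prime ideal of $\Lambda$ containing $\det(1-\sigma\mid\T)$. For $1\le i\le s$, define the prime ideal
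\[
\fc_i=(\fc,Y_0,Y_i)\subset\fP.
\]

\begin{prop}\label{core}
Suppose $\theta\ne0$, and that every prime factor of $\bth$ lying in some $\fc_i$ divides $\bD$. Then:
\begin{enumerate}
\item $\bth=\bq\bD$ for some $\bq\in\R_\fP$, and $\theta$ is a unit times $\bq(0)D$ in $\Lambda_{\p_x}$.
\item If $\theta\notin\fc$, then $\bq$ and $\bD$ have no common prime factor in $\R_\fP$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $P\in\fP$ be a prime factor of $\bD$. Then $\rho(P)$ is a non-unit, and it divides $Y_1\cdots Y_s$ by Proposition \ref{leading}. So $Y_i\mid\rho(P)$ for some $i$.

By Lemma \ref{relations}(1), we have $\bth\in(Y_i,e)\subset\fc_i$. So some prime factor $P'$ of $\bth$ lies in $\fc_i$. Then $Y_i\mid\rho(P')$, and $P'\mid\bD$ by hypothesis. But $Y_i^2\nmid\rho(\bD)$. It follows that $P$ and $P'$ are associates and that $P^2\nmid\bD$.

Thus every prime factor of $\bD$ in $\R_\fP$ is simple, divides $\bth$, and lies in some $\fc_i$. In particular $\bth=\bq\bD$ with $\bq\in\R_\fP$. Set $Y_1=\dots=Y_s=0$ in this identity and apply Lemma \ref{relations}(2). We may cancel $e^s\neq0$, then set $Y_0=0$, and cancel $e_0$. This proves (1).

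If $\bq$ had a prime factor in common with $\bD$, then $\bq\in\fc_i\R_\fP$ for some $i$. So $\bq(0)\in\fc\Lambda_{\p_x}$, and $\theta\in\fc$ by (1). This proves (2).
\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{A}]
If $\theta=0$ there is nothing to prove. If $\Sel(M_x)=0$, then $D$ is a unit in $\Lambda_{\p_x}$. Otherwise take $\sigma=\tau$ and $\fc=0$, which is allowed by \eqref{rk}. Then $\fc_i\subset(Y_0,\dots,Y_s)$, so Proposition \ref{trivial factors} verifies the hypothesis of Proposition \ref{core}. Hence $D\mid\theta$ in $\Lambda_{\p_x}$. If $\theta(x)\neq0$, it follows that $D(x)\neq0$, which means that $\Sel(M_x)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
By (\ref{examples}), the point $\Z_p\to\Q_p$ is admissible, and it is Zariski dense in $\Z_p$. Theorem \ref{A} gives $H^1_f(K,V_p\mathcal A)=0$, so $\Sel_{p^\infty}(\mathcal A/K)$ is finite.
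\end{proof}

\subsection{The main conjecture}

\begin{proof}[Proof of Theorem \ref{C}]
(1) Suppose $\theta=0$. Applying $(\mathrm{conv})$ with $m=1$, as in the proof of Lemma \ref{zeros}, shows that $D$ vanishes at every $p$-adic point. So $D=0$.

Suppose $\theta\neq0$, and take $\sigma=\tau$ and $\fc=0$. Since $\pi\notin\fc_i$, Proposition \ref{all factors} verifies the hypothesis of Proposition \ref{core}. Every prime factor of $\bq$ other than $\pi$ divides $\bth$, and hence $\bD$. By Proposition \ref{core}(2), there is no such factor. So $\bq$ is a unit times a power of $\pi$, as required.

(2) Let $x$ be the closed point, and let $\sigma=\tau g^{p^N}$ with $g$ as in \eqref{var}. Then $\sigma$ acts on $\overline T$ as $\tau$ does. Put
\[
E=\det(1-\sigma\mid\T)=\det(1-\gamma^{p^N}\tau\mid\T).
\]
The elements $\gamma^{p^N}$ are distinct in the domain $\Lambda/\pi$, and the polynomial $\det(1-Z\tau)$ has finitely many roots there. So $\pi\nmid E$ for large $N$.

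Since $\det(1-\tau\mid\T)=0$, the element $E$ is divisible by $\gamma^{p^N}-1$, and hence by the cyclotomic polynomials $\Phi_{p^j}(\gamma)$ for $1\le j\le N$. These are non-units. They are pairwise coprime, because none is divisible by $\pi$ and any two generate an ideal containing $p$. So for large $N$, the element $E$ has a prime factor $Q$ that does not divide $\theta$.

Take $\fc=(Q)$. By Proposition \ref{char zero factors}, every prime factor of $\bth$ divides $\bD$. Proposition \ref{core} therefore applies, and its part (2) shows that $\bq$ is a unit. Thus $(\theta)=(D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
The hypothesis for the trivial character, together with $\pi\nmid\theta$, gives $\theta\mid D$ in $\Lambda$. So it suffices to show that $\theta$ and $D$ differ by a unit in $\Lambda/\pi$. If $\Sel(\overline T)=0$, then $D$ is a unit and we are done.

Otherwise, take the patched elements attached to the closed point and $\sigma=\tau$. Choose a $p$-power root of unity $\zeta$ of degree greater than $s$ over $\cO[1/p]$. The local ring $\Lambda'=\Lambda\otimes_\cO\cO[\zeta]$ then surjects onto $B=k[Y]/Y^{s+1}$, with $\zeta\mapsto1+Y$. For large $n$, put
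\[
m=\ell_{1,n}\cdots\ell_{s,n},\qquad\chi=\zeta^{\psi_{1,n}+\dots+\psi_{s,n}}.
\]
The character $\chi$ is ramified at every prime dividing $m$. The Euler factor at $\ell_{0,n}$ is a unit by \eqref{sclr}. So, for $\F$-many $n$, \eqref{divisible} and Proposition \ref{leading} show that
\begin{equation}\label{orders}
\theta_m(\chi)\text{ has image in }Y^sB,\qquad D_m(\chi)\text{ has image a nonzero multiple of }Y^s.
\end{equation}
Fix such an $n$.

Modulo $(\pi,\zeta-1)$, the elements $\theta_m(\chi)$ and $D_m(\chi)$ are unit multiples of $\theta\prod_{\ell\mid m}E_\ell$ and $D\prod_{\ell\mid m}E_\ell$, where $E_\ell\in\Lambda$ is the Euler factor. Each $E_\ell$ is a polynomial over $\cO$, with constant term $1$, in the Frobenius element of $\ell$ in $\Gal(K_\infty/K)$. That element has infinite order, so $\pi\nmid E_\ell$. Hence $\theta_m(\chi)$ is nonzero modulo $(\pi,\zeta-1)$, and $\Lambda'/\theta_m(\chi)$ has no $p$-torsion by Weierstrass preparation.

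The hypothesis now gives $D_m(\chi)=q\,\theta_m(\chi)$ with $q\in\Lambda'$. By \eqref{orders}, $q$ is a unit. Reducing modulo $(\pi,\zeta-1)$ and cancelling the $E_\ell$ shows that $\theta$ and $D$ differ by a unit in $\Lambda/\pi$.
\end{proof}

\subsection{The analogue of Kolyvagin's conjecture}

\begin{proof}[Proof of Corollary \ref{E}]
In both cases $\rho(\bth)$ is a unit times $Y_1\cdots Y_s$. For Theorem \ref{C}(2), this holds because $\bq$ is a unit. For Theorem \ref{D}, it follows from \eqref{divisible} and \eqref{orders}, because $q$ is a unit.

Let $m=\ell_{1,n}\cdots\ell_{s,n}$. The Euler factor at $\ell_{0,n}$ is a unit. So, for $\F$-many $n$, the image of $\theta_m=\sum a_gg$ in $k[[Y_1,\dots,Y_s]]/(Y_1,\dots,Y_s)^{s+1}$ is a nonzero multiple of $Y_1\cdots Y_s$. This image is $\sum_ga_g\prod_i(1+Y_i)^{\psi_{i,n}(g)}$, and its coefficient of $Y_1\cdots Y_s$ is the sum in the statement.
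\end{proof}

\end{document}
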